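# Asymptotics for abelian varieties of large dimension: point counts and supersingularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how the number of principally polarized abelian varieties of dimension $g$ over a fixed finite field $\mathbb F_q$ grows with $g$. This answers a question of Lipnowski and Tsimerman. Almost all of these varieties are supersingular: their Frobenius equals $\pm\sqrt q$ if $q$ is a square, and has square $(-1)^gq$ otherwise. We obtain an expansion to every order, and explicit asymptotic equivalents for $q=p$ and $q=p^2$. The proof adapts the transfer principle for graphically divergent series, with isotypic components in the role of connected components.

## 1 Introduction

### 1.1 Motivation and historical context

Let $\mathcal A_g$ be the coarse moduli space of principally polarized abelian varieties of dimension $g$. The $\mathbb F_q$-forms of a rational point have total weight one, so that
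$$|\mathcal A_g(\mathbb F_q)|=\sum_{(A,\lambda)/\mathbb F_q}\frac1{|\operatorname{Aut}(A,\lambda)|}.$$
For fixed $g$ and large $q$, this number is close to $q^{g(g+1)/2}$, and most varieties are ordinary.

Lipnowski and Tsimerman [LT] asked how large $\mathcal A_g(\mathbb F_q)$ is when $q$ is fixed and $g\to\infty$. Over a prime field, they bounded the number of unpolarized varieties by $e^{O(g^2)}$ (see also [Le]). They also showed that the $g$th power of an elliptic curve can carry $g^{g^2/2}e^{O(g^2)}$ principal polarizations. Under an additional conjecture, they concluded that most principally polarized varieties contain, up to isogeny, a power of an elliptic curve of nearly full dimension. To our knowledge, neither a matching unconditional upper bound nor the typical isogeny class was known.

Growth of this speed is familiar in graph enumeration. Following Bender [Be] and Borinsky [Bo], Dovgal and Nurligareev [DN] developed an asymptotic transfer for sequences growing like $\alpha^{n^2}$. Such sequences are *gargantuan*: only the two ends of a convolution matter. A large object therefore has one giant component and a small remainder, and the possible remainders are the coefficients of a complete expansion. Our sequences lie outside the rings of [DN], but we show that the same mechanism governs them.

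### 1.2 Notations

Throughout, $q=p^a$ is fixed, all varieties and morphisms are defined over $\mathbb F_q$, and $\varphi$ is the Frobenius endomorphism. The degree of a polarization is the order of its kernel. The *mass* of a family $\mathcal X$ is $m(\mathcal X)=\sum1/|\operatorname{Aut}|$, summed over its isomorphism classes.

The letters $C,c$ denote positive constants that may change from line to line. They, and the constants implied by $O$ and $\asymp$, depend only on $q$ and on parameters declared fixed. We put $\varrho=\pi e^{3/2}$, and $\theta=1$ if $q$ is a square, $\theta=1/2$ otherwise. Our scale of growth is
$$G(n)=q^{n^2/4}\,(n/\varrho)^{\theta n^2+n/2},\qquad G(0)=1 .$$

### 1.3 Our contribution

**Definition 1.1.** A *basic polynomial* is an irreducible Weil polynomial $h$ of degree at most two. These are listed below, with three associated quantities.

| $h$ | $\Delta_h$ | $q_h$ | $u_h(n)$ |
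|---|---|---|---|
| $x\mp\sqrt q$, $q$ a square | $q$ | $q$ | $2n^2+n$ |
| $x^2-q$, $q$ not a square | $4q$ | $q$ | $n^2+n$ |
| $x^2-tx+q$, $t^2<4q$ | $4q-t^2$ | $q-t^2/4$ | $n^2$ |

A variety has *type* $h$ if $h(\varphi)=0$. The *defect* of a variety is the least codimension of an abelian subvariety of basic type. A variety of dimension $g$ is *typical* if $\varphi=\pm\sqrt q$ for square $q$, and if $\varphi^2=(-1)^gq$ for non-square $q$.

**Theorem 1.2.** *As $g\to\infty$,*
$$|\mathcal A_g(\mathbb F_q)|=q^{g^2/4}\Big(\frac g{\pi e^{3/2}}\Big)^{u/2}e^{O(g)},\qquad 
u=\begin{cases}2g^2+g,& q\text{ a square},\\ g^2+g,& q\text{ not a square, }g\text{ even},\\ g^2,& q\text{ not a square, }g\text{ odd}.\end{cases}$$
*The proportion of varieties that are not typical is $g^{-2g}e^{O(g)}$ if $q$ is a square, and $g^{-g/2}e^{O(g)}$ otherwise. Both assertions remain true if isomorphism classes are counted without weights.*

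Thus almost all varieties are supersingular, and $|\mathcal A_g(\mathbb F_q)|$ is asymptotic to the mass of one or two isogeny classes. For instance, by Appendix A,
$$|\mathcal A_g(\mathbb F_{p^2})|\sim2\prod_{j=1}^g\frac{|\zeta(1-2j)|}{2}\big(p^j+(-1)^j\big).$$

To state the expansion, let $\mathcal Y_{h,k}$ be the set of polarized varieties $(Y,\mu)$ of dimension $k$ on which $h(\varphi)$ is an isogeny killing $\ker\mu$. This set is finite and does not depend on $g$. Let $m_h(n;Y,\mu)$ be the mass of the triples $(X,\nu,\iota)$, where $(X,\nu)$ is polarized of type $h$ and dimension $n$, and $\iota\colon\ker\nu\to\ker\mu$ is an anti-isometry of Weil pairings.

**Theorem 1.3.** *For every fixed $r\ge1$,*
$$|\mathcal A_g(\mathbb F_q)|=\sum_{k=0}^{r-1}\ \sum_h\ \sum_{(Y,\mu)\in\mathcal Y_{h,k}}\frac{m_h(g-k;Y,\mu)}{|\operatorname{Aut}(Y,\mu)|}+O\big(C^gg^{-2\theta rg}G(g)\big).$$

The transfer needs a rough estimate for the remainder and a sharp one for the giant component. Let $U$ be the group $\{x\in\operatorname{End}^0(A):x^*x=1\}$, where $*$ is the Rosati involution. Its dimension depends only on the isogeny class.

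**Proposition 1.4.** *In an isogeny class of dimension $n$, the polarized varieties of degree at most $d$ have mass at most $C^{n^2}d^{Cn}n^{(\dim U)/2}$.*

**Proposition 1.5.** *Let $M_h(n,d)$ be the mass of polarized varieties of type $h$, dimension $n$ and degree at most $d$. Put $P_h(n)=q_h^{n^2/4}(n/\varrho)^{u_h(n)/2}$. Then $M_h(n,d)\le(2d)^{Cn}P_h(n)$. Moreover, $M_h(n,1)\ge C^{-n}P_h(n)$ whenever $M_h(n,1)\ne0$.*

### 1.4 Structure of the paper

Section 2 collects the prerequisites. Section 3 proves the two propositions, and Section 4 carries out the transfer. Section 5 lists open problems. Appendix A evaluates the leading term for $q=p$ and $q=p^2$.

## 2 Lattices and enumeration

In this section we translate masses into local volumes. The material is essentially known, but the normalization of measures will matter.

### 2.1 Local lattices

For $\ell\neq p$, let $T_\ell A$ be the Tate module, and put $\mathcal O=\mathbb Z_\ell$ and $F=\varphi$. For $\ell=p$, let $T_pA$ be the covariant Dieudonné module over $\mathcal O=W(\mathbb F_q)$, and let $F$ be its semilinear operator with $F^a=\varphi$.

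A *space of dimension $n$* is a module $V\cong T_\ell A\otimes\mathbb Q$, with $\dim A=n$, carrying a nondegenerate alternating form for which $F$ has the same multiplier as for a polarization. A *lattice* is an $\mathcal O$-lattice stable under $F$, and also under $pF^{-1}$ if $\ell=p$. Write $D^\#$ for the dual of $D$. We call $D$ *principal* if $D=D^\#$, and *maximal* if it is maximal subject to $D\subset D^\#$. The symbol $\operatorname{Hom}$ refers to linear maps commuting with $F$, and $U(V)$ is the group of such isometries.

We use the theorems of Tate and Honda [WM, Wa]:

- Simple isogeny classes correspond to irreducible Weil polynomials.
- Spaces are semisimple, and $\operatorname{Hom}(A,B)\otimes\mathbb Z_\ell=\operatorname{Hom}(T_\ell A,T_\ell B)$ for every $\ell$.
- Varieties with a quasi-isogeny to $A$ correspond to families of lattices equal to $T_\ell A$ for almost all $\ell$.

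An isotypic component of dimension $n$ contributes $u_h(n)$ to $\dim U$ if it has type $h$. Otherwise it contributes $2n^2/[\mathbb Q(\varphi):\mathbb Q]\le n^2/2$. Varieties of type $x^2-q$ have even dimension.

**Lemma 2.1.** *Let $\mathcal X,\mathcal Y$ be families of polarized varieties of dimension $n$. Suppose that every member of $\mathcal X$ has an isogeny of degree at most $N$ to a member of $\mathcal Y$, compatible with the polarizations. Then $m(\mathcal X)\le N^{Cn}m(\mathcal Y)$. The same holds for isogenies in the opposite direction.*

*Proof.* The module $\mathbb Z_\ell^r$ has at most $j^r$ submodules of index $j$. Hence a variety is the source or the target of at most $N^{Cn}$ isogenies of degree at most $N$. Now compute the mass of the family of these isogenies from either end. ∎

### 2.2 The mass formula

A nondegenerate symmetric form $B$ over $\mathbb Q_\ell$ or $\mathbb R$ defines the measure $|\det B(e_i,e_j)|^{1/2}dx_1\cdots dx_m$. On spaces of homomorphisms we use $\operatorname{Tr}(xy^*)$, where $\operatorname{Tr}$ is the $\mathcal O$-linear trace. On the Lie algebra of a unitary group we use $\frac12\operatorname{Tr}(xy^*)$. By the product formula, this gives the Tamagawa measure on $U$.

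A *genus* consists of the polarized varieties in an isogeny class whose lattices $T_\ell$ lie in prescribed isometry classes. The group $U$ is a product of restrictions of scalars of unitary groups and of forms of symplectic groups. It satisfies the Hasse principle, and its Tamagawa number $\tau$ lies between $1$ and $2^n$ [Ko, We]. Consequently, with $K_\ell=\operatorname{Aut}(T_\ell A,\lambda)$,
$$m(\text{genus})=\frac{\tau}{\operatorname{vol}U(\mathbb R)\,\prod_\ell\operatorname{vol}K_\ell}.\tag{2.1}$$

The group $U(\mathbb R)$ is a product of compact groups $\mathrm U(m)$ and $\mathrm{Sp}(m)$ of total rank $n$. For the three rows of Definition 1.1, it is $\mathrm{Sp}(n)$, $\mathrm{Sp}(n/2)^2$ and $\mathrm U(n)$. Fibering by spheres gives, up to $e^{O(m)}$, the volumes $\prod_{j\le m}(2\pi)^j/(j-1)!$ for $\mathrm U(m)$ and $\prod_{j\le m}(2\pi)^{2j}/(2j-1)!$ for $\mathrm{Sp}(m)$. Thus
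$$\frac1{\operatorname{vol}\mathrm U(m)}=\Big(\frac m{2\varrho}\Big)^{m^2/2}e^{O(m)},\qquad\frac1{\operatorname{vol}\mathrm{Sp}(m)}=\Big(\frac m\varrho\Big)^{m^2+m/2}e^{O(m)}.\tag{2.2}$$

For monic $f\in\mathbb Z[x]$, let $\mathfrak d(f)=\prod|\alpha-\beta|$, over ordered pairs of unequal roots counted with multiplicity. This is a positive integer. If $f$ is the characteristic polynomial of $\varphi$, then $\mathfrak d(f)\le C^{n^2}$.

Let $\Sigma$ be a finite set of primes containing the divisors of $2p\,\mathfrak d(f)\deg\lambda$. Outside $\Sigma$ the group $K_\ell$ is hyperspecial, and the orders of the finite classical groups give
$$\prod_{\ell\notin\Sigma}(\operatorname{vol}K_\ell)^{-1}=e^{O(n)}L^\Sigma(1,\chi).\tag{2.3}$$
Here $L(s,\chi)=\prod\zeta_K(s)/\zeta_{K^+}(s)$, over the CM factors $K$ of $\mathbb Q[\varphi]$, and the superscript removes the Euler factors in $\Sigma$. This function has degree at most $n$ and conductor at most $\mathfrak d(f)$. The convexity bound gives $L(1,\chi)\le C^n\mathfrak d(f)^{1/2}$.

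### 2.3 Extensions

Let $D\subset V$ and $E\subset V'$ be lattices in spaces of dimensions $n$ and $n'$. Let $\mathcal H$ be the space of all $\mathcal O$-linear maps $V\to V'$, and let $L$ consist of those sending $D$ into $E$. The operator $\sigma(x)=FxF^{-1}$ is semisimple, so $\mathcal H=\mathcal H_0\oplus\mathcal H_1$, the kernel and image of $1-\sigma$. Put
$$L'=L+\sigma L,\qquad \mathcal E=\{x\in\mathcal H:x-\sigma x\in L'\},\qquad\operatorname{Ext}(D,E)=\mathcal E/(L+\mathcal H_0).$$

If $\ell\ne p$, then $L'=L$. If $\ell=p$, bases adapted to $FD\subset D$ and $FE\subset E$ show that
$$L'=\{y:yFD\subset E,\ yD\subset p^{-1}FE\},\qquad [L':L]=q^{nn'}.$$
In both cases, $x\in\mathcal E$ exactly when $\{(e+xv,v):e\in E,\ v\in D\}$ is a lattice in our sense.

The next lemma is the local form of a formula of Milne [Mi].

**Lemma 2.2.** *Put $\Theta=q^{nn'}\prod(1-\beta/\alpha)$, over the eigenvalues $\alpha$ of $\varphi$ on $V$ and $\beta\ne\alpha$ on $V'$. Then*
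$$\operatorname{vol}\operatorname{Hom}(D,E)\cdot\operatorname{vol}\operatorname{Hom}(E,D)=|\Theta|_\ell\,|\operatorname{Ext}(D,E)|.$$
*If both spaces have type $h$, then $\Theta=\Delta_h^{nn'}$.*

*Proof.* We have $|\operatorname{Ext}(D,E)|=[L'\cap\mathcal H_1:(1-\sigma)L]$. Splitting the volumes of $L$ and $L'$ along $\mathcal H_0\oplus\mathcal H_1$ turns this into
$$[L':L]\cdot|\det(1-\sigma\mid\mathcal H_1)|_\ell^{-1}\cdot\frac{\operatorname{vol}(L\cap\mathcal H_0)}{\operatorname{vol}(\operatorname{pr}_0L')}.$$
Here $L\cap\mathcal H_0=\operatorname{Hom}(D,E)$, and $\operatorname{pr}_0L'$ is dual to $\operatorname{Hom}(E,D)$ under the $\mathbb Z_\ell$-linear trace. This proves the formula for $\ell\neq p$.

For $\ell=p$, that trace equals $a\operatorname{Tr}$, while the determinant equals $a^{\dim\mathcal H_0}\prod(1-\beta/\alpha)$. The powers of $a$ cancel. The last assertion follows by inserting the roots of $h$. ∎

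## 3 Growth of isogeny classes

We first bound the number of genera and the mass of each, which proves Proposition 1.4. We then evaluate the local masses for basic types by a recursion on the dimension.

### 3.1 Arbitrary classes

The idea of counting lattices as submodules over a two-dimensional ring comes from Yun [Yu], whose bounds are also used in [LT].

**Lemma 3.1.** *The module $\Phi=\mathbb Z_\ell[x]^e$ has at most $\ell^{4em}$ submodules of index $\ell^m$.*

*Proof.* Let $M$ have index $\ell^m>1$. Its image $M_0$ in $\Phi/\ell\Phi$ has index $\ell^j$ with $j\ge1$, and $M'=\{v:\ell v\in M\}$ has index $\ell^{m-j}$. By the Hermite normal form, there are at most $e^j\ell^{ej}\le\ell^{2ej}$ choices for $M_0$.

The module $M/\ell M'$ maps isomorphically onto $M_0$, which is free of rank $e$ over $\mathbb F_\ell[x]$. So $M$ is determined by $M'$, $M_0$ and the lifts of $e$ basis vectors to $M'/\ell M'$. The kernel of $M'/\ell M'\to\Phi/\ell\Phi$ is isomorphic to $(\Phi/M')[\ell]$, of order at most $\ell^j$. This leaves at most $\ell^{ej}$ lifts. Induction and summation over the compositions of $m$ give the bound $2^m\ell^{3em}$. ∎

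**Lemma 3.2.** *An isogeny class of dimension $n$ contains at most $C^{n^2}d^{Cn}$ genera of degree $d$.*

*Proof.* Let $f$ be its characteristic polynomial.

*Lattices at $\ell\ne p$.* Factor $f=\prod f_i^{e_i}$ over $\mathbb Z_\ell$. Let $R_i=\mathbb Z_\ell[x]/(f_i)$ have index $\delta_i$ in its normalization $O_i$. Since $O_i$ is a valuation ring, an $f_i$-isotypic lattice $T$ contains a basis of $O_iT$. We may therefore assume that $R_i^{e_i}\subset T\subset O_i^{e_i}$.

The $\mathbb Z_\ell$-dual of $R_i$ is isomorphic to $R_i$. Hence the dual of $T$ is a submodule of $R_i^{e_i}$ of index dividing $\delta_i^{e_i}$, and Lemma 3.1 leaves at most $\delta_i^{5e_i^2}$ possibilities.

A general lattice is a successive extension of isotypic ones. The extensions of two lattices with coprime characteristic polynomials are counted by the $\ell$-part of the resultant. Since $\delta_i^2$ divides $\operatorname{disc}f_i$, there are at most $|\mathfrak d(f)|_\ell^{-3}$ isomorphism classes in total.

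*Lattices at $p$.* Over $\mathbb Z_p$, the operator $F$ is semisimple with characteristic polynomial $f(x^a)$. The same argument gives at most $C^{n^2}$ underlying $\mathbb Z_p[F]$-modules.

The action of $W(\mathbb F_q)$ is determined by a representation $\kappa$ of its Teichmüller group, of order $q-1$. If two such representations agree modulo $p$, then $(q-1)^{-1}\sum_\zeta\kappa'(\zeta)\kappa(\zeta)^{-1}$ is an automorphism that intertwines them and commutes with $F$. So each module carries at most $p^{4a^2n^2}$ actions up to isomorphism.

*Forms.* Fix the lattices $T=T_\ell$. There are at most $d^{Cn}$ choices for the family of dual lattices $\lambda(T_\ell A)\subset T_\ell A^\vee$. Fix these too, choose one local form, and put $R=\operatorname{End}(T)\cap\operatorname{End}(T)^*$. The other forms correspond to units $\eta=\eta^*$ of $R$, and $\eta$ is equivalent to $v^*\eta v$ for $v\in R^\times$.

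For $\ell=2$, units congruent modulo $8$ are equivalent, by taking $v=(\eta^{-1}\eta')^{1/2}$. This leaves at most $8^{4n^2}$ classes.

For odd $\ell$, equivalence can be tested in $R/\operatorname{rad}R$ [Kn, II.4]. This finite algebra has at most $2n$ simple factors. Each gives at most two classes, and only one unless its involution is orthogonal.

Let $d_0\le(2q)^{2n}$ be the degree of $\varphi^2-q$ on the part of the variety where it is an isogeny. For $\ell\nmid2pdd_0$, the lattice splits orthogonally into two parts:

- On the first, $\varphi-\varphi^*$ is a central unit, so there is no orthogonal factor.
- The second is a unimodular symplectic module over the étale algebra $\mathbb Z_\ell[x]/(x^2-q)$.

The form is therefore unique at such primes. The remaining odd primes contribute at most $(2pdd_0)^{2n}$ classes. ∎

**Lemma 3.3.** *Let $(A,\lambda)$ have dimension $n$ and degree $d$, and take $V=V'$ in the definition of $\Theta$. Then, with $C$ independent of $\ell$,*
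$$\operatorname{vol}K_\ell\ge|2|_\ell^{Cn^2}\,|d|_\ell^{Cn}\,|\Theta|_\ell^{1/2}\,(1-1/\ell)^{Cn}.$$

*Proof.* Lemma 2.2 gives $\operatorname{vol}\operatorname{End}(T)\ge|\Theta|_\ell^{1/2}$. The order $R$ is the kernel of the natural map from $\operatorname{End}(T)$ to the group of additive maps $T^\#/T\to V/T^\#$. Its index is thus at most $|d|_\ell^{-Cn}$.

The symmetric and antisymmetric parts of $R$ satisfy $R^+\oplus R^-\supset2R$, and $\operatorname{vol}R^+\le1$ because the trace is integral. Hence $\operatorname{vol}R^-$ is at least the product of the first three factors in the statement.

For $\ell=2$, the group $K_\ell$ contains $\exp(4R^-)$. For odd $\ell$, the unitary group scheme of $R$ is smooth, and its special fibre has reductive rank at most $2an$. It therefore has at least $\ell^{\dim U}(1-1/\ell)^{2an}$ points over $\mathbb F_\ell$. ∎

*Proof of Proposition 1.4.* Consider a genus of degree $d'\le d$, and let $\Sigma$ be the set of prime divisors of $2pd'\mathfrak d(f)$. We have $|\Theta|\le C^{n^2}$ and
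$$\prod_{\ell\in\Sigma}(1-1/\ell)^{-1}\le1+|\Sigma|\le Cn^2+\log_2d .$$
By (2.3) and Lemma 3.3, $\prod_\ell(\operatorname{vol}K_\ell)^{-1}\le C^{n^2}d^{Cn}$. By (2.2), $1/\operatorname{vol}U(\mathbb R)\le C^nn^{(\dim U)/2}$. Now apply (2.1) and Lemma 3.2, and sum over $d'$. ∎

### 3.2 A local recursion for basic types

Fix $h$ and a prime $\ell\mid2q\Delta_h$. All spaces in this subsection have type $h$. Let $S$ be the space of a polarized simple variety of type $h$, and let $s$ be its dimension. By the Jordan–Zassenhaus theorem, $S$ contains finitely many lattices $E_1,E_2,\dots$ up to $\operatorname{Aut}(S)$. Passing to a maximal order shows that every lattice $D$ in a space of dimension $n$ satisfies
$$\ell^CE_1^{n/s}\subset D\subset E_1^{n/s}\tag{3.1}$$
under a suitable identification of the underlying module with $S^{n/s}$.

For a unimodular group $\Gamma$ acting on a set $\mathcal X$ with compact open stabilizers, put $[\mathcal X/\Gamma]=\sum1/\operatorname{vol}\Gamma_D$, summed over the orbits. If $Q\subset\Gamma$ is closed and unimodular and $\mathcal X_0\subset\mathcal X$ is $Q$-stable, then
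$$[\mathcal X_0/Q]=\sum_{D\in\mathcal X/\Gamma}\frac{\operatorname{vol}\{\gamma Q:\gamma^{-1}D\in\mathcal X_0\}}{\operatorname{vol}\Gamma_D}.\tag{3.2}$$

Let $\mathcal P(V)$ be the set of principal lattices in $V$. It has finitely many $U(V)$-orbits, by the proof of Lemma 3.2. We estimate $[\mathcal P(V)/U(V)]$ by removing an isotropic copy of $S$, in the spirit of the inductive proofs of Siegel's formula [We].

**Lemma 3.4.** *Let $Q$ be a continuous map from a compact abelian group to a finite abelian group $B$, such that $\beta(x,y)=Q(x+y)-Q(x)-Q(y)$ is biadditive. Then the probability that $Q$ vanishes is at least a positive number depending only on $|B|$.*

*Proof.* Take $N$ independent uniform elements. By Ramsey's theorem, if $N$ is large in terms of $|B|$, some $2|B|$ of them have equal values of $Q$ and equal pairwise values of $\beta$. Then $Q$ vanishes on their sum. Every nonempty subset sum is uniform, so the probability is at least $2^{-N}$. ∎

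For a compact open set $B\subset\operatorname{Hom}(Y,V)$, let $\rho_B$ be the density of the image of its measure under $x\mapsto x^*x$. It is a function on the space $\operatorname{End}(Y)^+$ of self-adjoint maps.

**Lemma 3.5.** *Fix a lattice $E$ in a space $Y$. Let $V$ have dimension $n$, let $D\in\mathcal P(V)$, and put $\Lambda=\operatorname{Hom}(E,D)$. Then $\operatorname{vol}\Lambda=e^{O(n)}$. For large $n$, the density $\rho_\Lambda$ is continuous, and*
$$\rho_\Lambda\le C\operatorname{vol}\Lambda,\qquad\rho_\Lambda(0)\ge c\operatorname{vol}\Lambda.$$

*Proof.* By (3.1), $\Lambda$ agrees with $\operatorname{Hom}(E,E_1)^{n/s}$ up to multiplication by a bounded power of $\ell$. In the same sense, its dual under $\operatorname{Tr}(xy)$ agrees with $\operatorname{Hom}(D,E)$. Taking adjoints, its dual $\Lambda^\#$ under $\operatorname{Tr}(xy^*)$ agrees with $\Lambda$. As $\Lambda$ has rank $O(n)$, the first claim follows.

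Let $\psi$ be the standard additive character, and let $J(\xi)$ be the mean of $\psi(\operatorname{Tr}\xi x^*x)$ over $\Lambda$. Expanding the square gives
$$|J(\xi)|^2\le\mathbb P(2x\xi\in\Lambda^\#).$$
The algebra $\operatorname{End}(Y)$ acts faithfully on each of the $n/s$ summands $\operatorname{Hom}(Y,S)$. Hence there is a fixed $j_0$ such that this probability is at most $\ell^{-(j-j_0)n/s}$ whenever $\xi\notin\ell^{1-j}\operatorname{End}(E)$ and $j>j_0$.

Put $\Xi=\ell^{-j_0}\operatorname{End}(E)\cap\operatorname{End}(Y)^+$. The integral of $|J|$ outside $\Xi$ tends to zero as $n\to\infty$, uniformly in $D$. Fourier inversion gives continuity and
$$\rho_\Lambda(t)/\operatorname{vol}\Lambda=\operatorname{vol}\Xi\cdot\mathbb P(x^*x-t\in\Xi^\#)+o(1).$$
This proves the upper bound. The values $x^*x$ lie in the fixed lattice $\operatorname{Hom}(E,E^\#)$, so Lemma 3.4 gives the lower bound at $t=0$. ∎

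**Proposition 3.6.** *If $V$ has dimension $n$ and $\mathcal P(V)\neq\emptyset$, then*
$$[\mathcal P(V)/U(V)]=|\Delta_h|_\ell^{-n^2/4}e^{O(n)}.$$

*Proof.* Let $|\gamma|$ be the modulus of $\gamma\in\operatorname{Aut}(S)$ on $S$. The maps $x\mapsto x\gamma$ on $\operatorname{Hom}(S,V)$ and $t\mapsto\gamma^*t\gamma$ on $\operatorname{End}(S)^+$ have moduli $|\gamma|^{bn}$ and $|\gamma|^{b'}$, with fixed $b>0$ and $b'$. Indeed, all three determinants are powers of the reduced norm to $\mathbb Q$. Fix a Haar measure on $S$ and define
$$w(V)=\sum_i(\operatorname{vol}E_i)^{bn}\sum_{D\in\mathcal P(V)/U(V)}\frac{\operatorname{vol}\operatorname{Hom}(E_i,D)}{\operatorname{vol}U(V)_D}.$$
By Lemma 3.5, $w(V)=[\mathcal P(V)/U(V)]\,e^{O(n)}$.

For large $n$ we can write $V=H\perp V'$, where $H=S\oplus\tilde S$ is a fixed hyperbolic space. We shall prove that
$$w(V)\asymp|\Delta_h|_\ell^{-sn}\,w(V').\tag{3.3}$$
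Iteration then proves the proposition, since $s\big(n+(n-2s)+\cdots\big)=n^2/4+O(n)$ and there are finitely many spaces of bounded dimension.

*Step 1: primitive maps.* Let $\operatorname{Pr}(E,D)$ be the compact open set of $x\in\operatorname{Hom}(S,V)$ with $x^{-1}D=E$. On this set $x\mapsto x^*x$ is a submersion. Hence $\rho_{\operatorname{Pr}(E,D)}$ is continuous, and its value $r(E,D)$ at $0$ is the fibre measure of the isotropic elements.

Up to a null set, $\operatorname{Hom}(E_i,D)$ is the disjoint union of the sets $\operatorname{Pr}(E',D)$ with $E'\supset E_i$. If $E'=\gamma^{-1}E_j$, a change of variables gives
$$(\operatorname{vol}E_i)^{bn}\,r(E',D)\asymp[E':E_i]^{b'-bn}(\operatorname{vol}E_j)^{bn}\,r(E_j,D),$$
and the same relation for the suprema of the densities. For large $n$, the sum $\sum_{E'}[E':E_i]^{b'-bn}$ is bounded. So the series of densities converges uniformly, and Lemma 3.5 yields
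$$\sum_i(\operatorname{vol}E_i)^{bn}\operatorname{vol}\operatorname{Hom}(E_i,D)\asymp\sum_i(\operatorname{vol}E_i)^{bn}\,r(E_i,D).\tag{3.4}$$

*Step 2: unfolding.* By Witt's theorem, $U(V)$ is transitive on injective isotropic maps $S\to V$. The stabilizer of the inclusion is $Q=U(V')\ltimes N$, where $N$ is an extension of $\operatorname{Hom}(V',S)$ by a fixed vector group $Z$. Give $Q$ the product measure.

With our normalization, the decomposition
$$\operatorname{Lie}U(V)=\operatorname{Lie}U(V')\oplus\operatorname{Lie}U(H)\oplus\operatorname{Hom}(H,V')$$
is an isometry. The last summand consists of two mutually dual copies of $\operatorname{Hom}(S,V')$. One lies in $\operatorname{Lie}Q$, and the other maps identically into the tangent space of the orbit. So the quotient measure and the fibre measure differ by a constant depending only on $H$.

Fix $E=E_i$. A principal lattice $D$ with $D\cap S=E$ induces the principal lattice $D'=(D\cap S^\perp)/E$ in $V'$. Let $\mathcal P(E,D')$ be the set of such $D$ with given $D'$. Then (3.2) gives
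$$\sum_D\frac{r(E,D)}{\operatorname{vol}U(V)_D}\asymp\sum_{D'}\frac{[\mathcal P(E,D')/N]}{\operatorname{vol}U(V')_{D'}}.\tag{3.5}$$

*Step 3: extensions.* Use the notation of Section 2.3 for the pair $(D',E)$. Put $D_0=E\oplus D'\oplus\tilde E$, where $\tilde E\subset\tilde S$ is dual to $E$. Call a map *integral* if it preserves $D_0$.

Ignore $F$ for a moment. The self-dual $\mathcal O$-lattices inducing $E$ and $D'$ are the lattices $\exp(y+z)D_0$, where $y=x-x^*$ with $x\in\mathcal H$, and $z\colon\tilde S\to S$ is linear and infinitesimally symplectic. They are parametrized by $x$ modulo $L$ and, once a representative $x$ is chosen, by $z$ modulo integral maps. Such a lattice is stable exactly when
$$e^{-y-z}Fe^{y+z}=F+[F,y]+\big([F,z]+\tfrac12[[F,y],y]\big)$$
is integral. The three terms lie in different blocks, and the second is integral exactly when $x\in\mathcal E$.

For such $x$, the admissible $z$ form either the empty set or a coset of the fixed group $\{z:[F,z]\text{ integral}\}$. This group is compact modulo $Z$. Each nonempty fibre therefore has the same finite positive mass modulo $Z$. The quotient $N/Z$ acts on $\mathcal E/L$ with orbit set $\operatorname{Ext}(D',E)$ and stabilizer $\operatorname{Hom}(D',E)$.

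We claim that at least a fixed proportion of the fibres are nonempty. The compact group $\mathcal E\cap\mathcal H_1$ surjects onto $\operatorname{Ext}(D',E)$. It lies in $\ell^{-C}L$, because $(1-\sigma)^{-1}$ is a fixed polynomial in $\sigma$ on $\mathcal H_1$ and $\sigma L\subset\ell^{-1}L$. On this group, $\frac12[[F,y],y]$ modulo integral maps is thus a quadratic map to a fixed finite group. By Lemma 3.4 it vanishes with probability at least $c$, and then $z=0$ is admissible.

Together with Lemma 2.2, this gives
$$[\mathcal P(E,D')/N]\asymp\frac{|\operatorname{Ext}(D',E)|}{\operatorname{vol}\operatorname{Hom}(D',E)}=|\Delta_h|_\ell^{-s(n-2s)}\operatorname{vol}\operatorname{Hom}(E,D').$$
Substitution in (3.5) and (3.4) proves (3.3). ∎

**Corollary 3.7.** *The set $\mathcal M(V)$ of maximal lattices satisfies $[\mathcal M(V)/U(V)]\le C^n|\Delta_h|_\ell^{-n^2/4}$.*

*Proof.* If $T$ is maximal, then $T^\#/T$ has no nonzero isotropic subobject, and so is killed by $\ell$. Since $h(\varphi)=0$, the isotropy of the subobject generated by one vector is a bounded system of homogeneous quadratic equations over $\mathbb F_\ell$. By the Chevalley–Warning theorem, $T^\#/T$ has bounded order. It thus has finitely many isometry types.

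Fix one type that occurs. By negating the form on one example, we obtain a fixed lattice $E\subset Y$ of the opposite type. Every $T$ of the given type glues with $E$ to a principal lattice $D\supset E$ in $V\perp Y$ with $D\cap V=T$.

Apply (3.2) to $U(V)\subset U(V\perp Y)$, comparing measures as in Step 2. The mass of these $T$ is at most
$$C\sum_D\frac{\rho_{\operatorname{Hom}(E,D)}(1)}{\operatorname{vol}U(V\perp Y)_D}.$$
Lemma 3.5 and Proposition 3.6 finish the proof. ∎

*Proof of Proposition 1.5.* Let $\Sigma$ be the set of prime divisors of $2q\Delta_h$. By (2.2),
$$\Delta_h^{n^2/4}/\operatorname{vol}U(\mathbb R)=P_h(n)e^{O(n)}.$$

For the upper bound, Lemma 2.1 allows us to assume that all $T_\ell$ are maximal. Fix the degree $d'\le d$. Outside $\Sigma$, the lattices are maximal symplectic or Hermitian lattices over an étale algebra, so their isometry classes are determined by $d'$. They contribute at most $(2d)^{Cn}$ to (2.1), by (2.3) and Lemma 3.3. At each $\ell\in\Sigma$ there are at most two spaces of dimension $n$, and Corollary 3.7 applies. Multiply these bounds and sum over $d'$.

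For the lower bound, start from one principally polarized variety and let $T_\ell$ range over all principal lattices for $\ell\in\Sigma$. Then apply (2.1), (2.3) and Proposition 3.6, noting that $L^\Sigma(1,\chi)$ is a fixed positive number. ∎

## 4 Asymptotic transfer for abelian varieties

We now show that the cost of gluing a giant component to a remainder is too small to offset the growth of $G$. The proofs of the main theorems follow.

### 4.1 Giant component and remainder

The next lemma is the gargantuan property of [DN], with room for a gluing factor.

**Lemma 4.1.** *For fixed $B\ge1$ and $r\ge0$,*
$$\sum_{r\le k\le g/2}B^{kg}G(k)G(g-k)\le C^gg^{-2\theta rg}G(g).$$

*Proof.* Replacing $k$ and $g-k$ by $g$ in the bases gives
$$G(k)G(g-k)\le C^{kg}g^{-2\theta k(g-k)}G(g).$$
For $g\ge6r$, we have $k(g-k)-r(g-r)\ge(k-r)g/3$. So, for large $g$, the resulting bounds are dominated by a geometric series starting at $k=r$. ∎

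**Proposition 4.2.** *Fix $r\ge0$. The polarized varieties of dimension $g$, degree at most $d$ and defect at least $r$ have mass at most $(2d)^{Cg}g^{-2\theta rg}G(g)$.*

*Proof.* There are at most $C^{n^2}$ isogeny classes of dimension $n$, since the coefficients of their polynomials are bounded by $C^n$. By Proposition 1.4, the polarized varieties of dimension $n$ and degree at most $d$ have total mass at most
$$C^{n^2}d^{Cn}G(n).\tag{4.1}$$

If the defect exceeds $g/2$, then every basic component has dimension less than $g/2$, so $\dim U\le\theta g^2+g$. These varieties have mass at most $C^{g^2}d^{Cg}g^{\theta g^2/2}$, which is admissible.

Suppose that the defect is $k\le g/2$. Let $X$ be an isotypic component of type $h$ and dimension $g-k$, and put $Y=h(\varphi)A$. The isogeny $X\times Y\to A$ has kernel
$$X\cap Y\subset\ker\big(h(\varphi)|_Y\big),$$
of order at most $(4q)^{2k}$. Since $\operatorname{Hom}(X,Y)=0$, the polarization pulls back to a product, of degree at most $d(4q)^{4k}$. By Lemma 2.1, Proposition 1.5 and (4.1), these varieties have mass at most
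$$(2d)^{Cg}\,C^{kg}\,G(k)\,P_h(g-k).\tag{4.2}$$
There are finitely many $h$, and $P_h(n)\le C^nG(n)$. Lemma 4.1 completes the proof. ∎

*Proof of Theorem 1.3.* Let $g>2r$, and let $(A,\lambda)$ be principally polarized of defect $k<r$. Then $h$, $X$ and $Y$ above are unique. Let $\nu$ and $\mu$ be the induced polarizations.

The kernel of $X\times Y\to A$ is isotropic in $\ker\nu\times\ker\mu$, has order $(\deg\nu\deg\mu)^{1/2}$, and meets both factors trivially. It is therefore the graph of an anti-isometry, and $(Y,\mu)\in\mathcal Y_{h,k}$. Conversely, the quotient by such a graph is principally polarized [Mu, §23]. These constructions are inverse to each other and preserve automorphisms. So the $k$th term of the expansion is the mass of the varieties of defect $k$, and Proposition 4.2 bounds the rest. ∎

### 4.2 Removing the weights

**Proposition 4.3.** *For large $g$, every family $\mathcal X$ of principally polarized varieties of dimension $g$ has at most $g^Cm(\mathcal X)+g^{-3g}G(g)$ isomorphism classes.*

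*Proof.* By Minkowski's bound [Se], the geometric automorphism groups have order at most $g^{3g}$. We discard two families.

First consider the varieties that have defect at least $10$, or whose giant component has type $x^2-tx+q$ with $t\neq0$. By Proposition 4.2, (4.2) and the inequality $q_h<q$, their mass is at most $C^gg^{-10g}G(g)$. Discard them together with all their twists. This removes at most $C^gg^{-4g}G(g)$ classes.

Let $\gamma$ be an automorphism of a remaining polarized variety. Then $\varphi\gamma$ is the Frobenius of a twist. Each of $\varphi^2$ and $(\varphi\gamma)^2$ equals $q$ or $-q$ on a subspace of codimension less than $20$ in the rational Tate module. Hence $\gamma^2$ equals $1$ or $-1$ on a subspace of codimension less than $40$. As its characteristic polynomial is integral, $\gamma$ has bounded order.

Next, suppose that the eigenvalues $1$ and $-1$ of some $\gamma$ both have multiplicity at least $20$. The subvariety $Y=(\gamma-1)A$ and its orthogonal complement $X$ both have dimension at least $10$. Their intersection is killed by the order of $\gamma$, so it has order at most $C^k$, where $k=\min(\dim X,\dim Y)$. By Lemma 2.1, Proposition 4.2 with $r=0$, and Lemma 4.1, such varieties have mass at most
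$$\sum_{10\le k\le g/2}C^{kg}G(k)G(g-k)\le C^gg^{-10g}G(g).$$
Discarding them removes at most $C^gg^{-7g}G(g)$ classes.

For the varieties left, the trace of every automorphism is an integer within a bounded distance of $0$ or $\pm2g$. Blichfeldt's lemma [Se] states that the order of the group divides $\prod(2g-v)$, over the distinct traces $v\ne2g$. The order is thus at most $g^C$. ∎

### 4.3 The typical variety

*Proof of Theorem 1.2.* If $q$ is a square, there are elliptic curves of both types $x\mp\sqrt q$. If not, there is an elliptic curve of type $x^2+q$ [Wa]. In that case, the Weil restriction of a curve over $\mathbb F_{q^2}$ with Frobenius $q$ is a principally polarized surface of type $x^2-q$. Taking powers, we see that both bounds of Proposition 1.5 apply to these types.

Propositions 1.5 and 4.2 now give the following masses, in units of $G(g)e^{O(g)}$.

| Case | Typical | Other, defect $0$ | Positive defect |
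|---|---|---|---|
| $q$ a square | $1$ | at most $e^{-cg^2}$ | $g^{-2g}$ |
| $q$ not a square, $g$ even | $1$ | $g^{-g/2}$ | at most $g^{-g}$ |
| $q$ not a square, $g$ odd | $g^{-g/2}$ | at most $e^{-cg^2}$ | $g^{-g}$ |

The lower bound in the middle of the second row comes from the type $x^2+q$. The lower bounds in the last column come from products of a typical variety of dimension $g-1$ with an elliptic curve of another type. This proves the theorem for masses, and Proposition 4.3 extends it to isomorphism classes. ∎

**Remark 4.4.** For non-square $q$, a typical variety has $(q-(-1)^g)^g$ rational points. Thus almost every principally polarized variety of large even dimension over $\mathbb F_2$ has exactly one rational point.

**Remark 4.5.** For $q=p$ and odd $g$, Theorem 1.2 confirms the picture proposed in [LT], with an elliptic power of full dimension. For even $g$, the real Weil numbers $\pm\sqrt p$ dominate, and the elliptic factor appears only over $\mathbb F_{p^2}$.

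## 5 Discussion and open problems

Our constants depend on $q$. The quantity $G(g)$ overtakes $q^{g(g+1)/2}$ near $g=\varrho\,q^{1/(4\theta)}$. This suggests a transition from ordinary to supersingular behaviour at that dimension when $g$ and $q$ grow together. We have not proved that it takes place.

For $q=p^a$ with $a\ge3$, we identify the leading term as the mass of the typical varieties, but evaluate it only up to $e^{O(g)}$. An exact version of recursion (3.3) would remove this factor.

Proposition 4.3 shows that the number of isomorphism classes is at most $g^C|\mathcal A_g(\mathbb F_q)|$. Bannai's theorem on unimodular lattices [Ba] leads us to expect that the ratio tends to $2$.

## Appendix A. Values of the leading term

### A.1 The field $\mathbb F_{p^2}$

If $\varphi=\pm p$, then $FT_p=pF^{-1}T_p$, so the variety is superspecial. Every principally polarized superspecial variety has exactly one model for each sign, and all its automorphisms are defined on that model. The superspecial mass is $\prod_{j\le g}\frac12|\zeta(1-2j)|(p^j+(-1)^j)$ [Ek]. This gives the formula stated after Theorem 1.2.

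### A.2 The field $\mathbb F_p$

Put $p'=(-1)^gp$ and $K=\mathbb Q(\sqrt{p'})$, with quadratic character $\chi$. We read $L(s,\chi^j)$ as $\zeta(s)$ for even $j$. Then
$$|\mathcal A_g(\mathbb F_p)|\sim\frac{\kappa_g}{2^g}\times\begin{cases}\prod_{j=1}^{g/2}\zeta_K(1-2j),&g\text{ even},\\[2pt] \prod_{j=1}^g|L(1-j,\chi^j)|,&g\text{ odd}.\end{cases}$$
Here $\kappa_g=1$ if $p'\not\equiv1\pmod4$. Otherwise $\kappa_g$ is given below, where the binomial coefficients are Gaussian and $s_j$ counts the invertible symmetric $j\times j$ matrices over $\mathbb F_2$.

| | $p'\equiv1\pmod 8$ | $p'\equiv5\pmod8$ |
|---|---|---|
| $g$ even | $\sum_j\binom{g/2}j_4^2\,\#\mathrm{Sp}_{2j}(\mathbb F_2)$ | $\sum_j\binom{g/2}j_{16}\dfrac{\#\mathrm{Sp}_{2j}(\mathbb F_4)}{\#\mathrm{Sp}_{2j}(\mathbb F_2)}$ |
| $g$ odd | $\sum_j\binom gj_2s_j=2^{g(g+1)/2}$ | $\sum_j\big\lvert\binom gj_{-2}\big\rvert\,s_j\dfrac{\#\mathrm U_j(\mathbb F_2)}{\#\mathrm{GL}_j(\mathbb F_2)}$ |

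By Theorem 1.2, it suffices to compute the mass of the typical varieties. Those with an action of $O_K$ form one genus with hyperspecial stabilizers when $g$ is even. When $g$ is odd, they correspond to definite unimodular Hermitian $O_K$-lattices. In both cases their total mass is the displayed expression without $\kappa_g$ [GHY, HK]. This settles the case $\mathbb Z[\varphi]=O_K$.

Otherwise, put $O=O_K\otimes\mathbb Z_2$, so that $\mathbb Z_2[\varphi]=\mathbb Z_2+2O$. Let $T_0$ be the largest $O$-submodule of a principal lattice $T$. Then $T_0^\#=OT$, and $T_0^\#/T_0$ is a free $O/2O$-module. It is symplectic of rank $2j$ for even $g$, and Hermitian of rank $j$ for odd $g$.

The lattices $T$ with given $T_0$ correspond to the $\mathbb F_2$-structures of this module on which the form takes values in $\mathbb F_2$. In each summand of the table, the Gaussian factor is the volume of a hyperspecial subgroup divided by that of the stabilizer of $T_0$. The remaining factor counts the $\mathbb F_2$-structures.

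For odd $g$, a change of the Hermitian invariant at $2$ is compensated at $p$ by scaling the form by a unit, which does not alter the volume there. The case $g=2$ of this computation is due to Xue and Yu [XY].
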